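# Small ultrafilter and dominating numbers at ω₁

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is consistent, relative to ZFC alone, that $2^{\aleph_1}=\aleph_3$ while a uniform ultrafilter on $\omega_1$ is generated by $\aleph_2$ sets. This answers a question of Kunen. In the same model, $\aleph_2$ functions dominate all functions from $\omega_1$ to $\omega$, which answers a question of Jech and Prikry. There is also a family of $\aleph_2$ uncountable sets such that every uncountable subset of $\omega_1$ contains one of them, which answers a second question of Kunen. The last two conclusions are consistent with an arbitrarily large continuum, and with $2^{\aleph_0}<2^{\aleph_1}$.

## 1. Introduction

Cummings and Shelah [3] showed that the bounding and dominating numbers of ${}^\kappa\kappa$ can be controlled freely at all regular $\kappa$. In particular, they can be smaller than $2^\kappa$. For other basic invariants, it has remained unknown whether they can be smaller than $2^\kappa$ at $\kappa=\omega_1$. We consider three:

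- $\mathfrak u(\omega_1)$ is the least size of a base of a uniform ultrafilter on $\omega_1$.
- $\mathfrak d(\omega_1,\omega)$ is the cofinality of ${}^{\omega_1}\omega$ under pointwise domination.
- $\pi(\omega_1)$ is the least size of a family of uncountable subsets of $\omega_1$ such that every uncountable subset of $\omega_1$ contains a member of the family.

By diagonalization, each is at least $\aleph_2$. Kunen asked whether $\mathfrak u(\omega_1)<2^{\aleph_1}$ is consistent, and whether $\pi(\omega_1)=\aleph_2<2^{\aleph_1}$ is consistent. Jech and Prikry [8] asked whether $\mathfrak d(\omega_1,\omega)<2^{\aleph_1}$ is consistent. These are Problems 8.5, 8.4 and 8.1 in Miller's list [11].

**Previous results.** Kunen obtained $\mathfrak u(\omega)<2^{\aleph_0}$. Using large cardinals, $\mathfrak u(\kappa)<2^\kappa$ has been obtained:

- at a supercompact $\kappa$, by Carlson (unpublished; see [1, 2]);
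- at $\aleph_\omega$, by Garti, Gitik and Shelah [4];
- at $\aleph_{\omega+1}$ and at a weakly inaccessible $2^{\aleph_0}$, by Raghavan and Shelah [12].

The preprint [15] announces it at $\aleph_n$ for $3\le n<\omega$. The case of $\omega_1$ is recorded as open in [1, 12, 14, 15]. Jech and Prikry [8] proved that $\mathfrak d(\omega_1,\omega)=2^{\aleph_1}$ if $2^{\aleph_0}\le\aleph_2$ or $2^{\aleph_0}<\min(2^{\aleph_1},\aleph_{\omega_1})$.

We answer all three questions positively.

**Theorem A.** Assume GCH. In some cofinality-preserving forcing extension,
$$\mathfrak u(\omega_1)=\mathfrak d(\omega_1,\omega)=\pi(\omega_1)=\aleph_2<\aleph_3=2^{\aleph_0}=2^{\aleph_1}.$$

**Theorem B.** Assume GCH, and let $\lambda\ge\aleph_3$ be a cardinal of uncountable cofinality. In some cofinality-preserving forcing extension,
$$\mathfrak d(\omega_1,\omega)=\pi(\omega_1)=\aleph_2\quad\text{and}\quad 2^{\aleph_0}=\lambda .$$

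For $\lambda=\aleph_{\omega_1}$, König's theorem gives $2^{\aleph_0}<2^{\aleph_1}$ in Theorem B. So both bounds of Jech and Prikry are sharp. In Section 7 we show that CH must fail in any positive solution of the ultrafilter problem.

**Method.** We first build a model $V_1$ of $2^{\aleph_1}=\aleph_2$ containing a family of systems of equations in $\lambda$ binary unknowns. The family is directed modulo finite sets. We then force over $V_1$ with the finite modifications of these systems. This adds $\lambda$ reals, yet a single condition can reduce $\aleph_1$ names to finitely many possibilities each. Each system comes with a proper forcing of size $\aleph_1$ that adds it. Isomorphic copies of a system share one generic, and this keeps $2^{\aleph_1}$ small in $V_1$.

The construction draws on Grigorieff's forcing [5], Jensen's sealing of dense sets by generic conditions [9], and Koszmider's chains modulo finite [10]. It also uses Todorcevic's method of models as side conditions, and amalgamation of isomorphic conditions as in Shelah's historic forcing. Besides standard forcing theory, the proofs rely on two classical facts.

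**Halpern–Läuchli theorem** ([6]; see [13, Chapter 3]). For every finite colouring of $(2^{<\omega})^m$ there are a colour, a number $l$, and nodes $y^*_0,\dots,y^*_{m-1}\in 2^l$ with the following property. For every $n\ge l$ there are sets $Y_j\subseteq 2^{<\omega}$ such that all of $\prod_jY_j$ has that colour, and every extension of $y_j^*$ of length $n$ has an extension in $Y_j$.

**Minimal idempotents** ([7, Chapter 2]). Every compact Hausdorff right topological semigroup has an idempotent belonging to a minimal left ideal.

## 2. Equations and frames

The ground model $V$ satisfies GCH. We prove the two theorems together. In *Case A*, $\lambda=\omega_3$. In *Case B*, $\lambda$ is as in Theorem B.

### Conventions

A *model* is a countable elementary submodel $M$ of a fixed large $H(\theta)$, with $\lambda\in M$. Put $\delta_M=M\cap\omega_1$. "Almost all" means club many.

A generic filter $G$ is *$M$-generic* if it meets $D\cap M$ for every dense $D\in M$. In that case $M[G]\prec H(\theta)^{V[G]}$ and $M[G]\cap V=M$.

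A *chain* is a continuous $\in$-increasing sequence $\langle M_\alpha:\alpha<\omega_1\rangle$ of models. If the chain belongs to $M$ and $\delta=\delta_M$, then $M\cap\bigcup_\alpha M_\alpha=M_\delta$. Hence
$$A\cap M=A\cap M_\delta\quad\text{whenever }A\in M_\delta\text{ and }|A|\le\aleph_1. \tag{1}$$

Let $\mathbb B$ be a regular subalgebra of $\mathbb B'$, and let $G\subseteq\mathbb B$ be generic. Then $\mathbb B'/G$ denotes the set of elements of $\mathbb B'$ compatible with every member of $G$. A statement *can be forced below $b$ over $G$* if some $b'\le b$ in $\mathbb B'/G$ forces it. Equivalently, it holds in $V[G']$ for some generic $G'\supseteq G$ containing $b$. We usually omit dots on names. We write $p=^*q$ if $p\triangle q$ is finite.

### Equations

An *equation* is a formal expression of one of the following forms, where $\eta<\lambda$ and $\varepsilon\in\mathbb Z/2$:

- $x_\eta=\varepsilon$, a *constant equation* (a *zero equation* if $\varepsilon=0$);
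- in Case A only, $x_\eta=x_\xi+\varepsilon$ with $\xi<\eta$, a *link*.

Its *head* is $\eta$. Its *support* is $\{\eta\}$ or $\{\xi,\eta\}$, respectively.

A *system on $X\subseteq\lambda$* is a set $p$ of equations with distinct heads and with supports contained in $X$. Let $[p]\subseteq2^\lambda$ be its set of solutions. A coordinate is *free* if it is not a head. Every assignment to the free coordinates extends to a unique solution. Each coordinate of that solution depends on at most one free coordinate, which is no larger than itself. Consequently:

$$\text{If }[q]\subseteq[p],\text{ every head of }p\text{ is a head of }q.\text{ If also their heads coincide, }[q]=[p].\tag{2}$$

We identify a finite partial function from $\lambda$ to $2$ with a set of constant equations.

Let $\Sigma(X)$ be the set of supports of equations with head in $X$, and let
$$\partial X=\{u\in\Sigma(X):u\not\subseteq X\}.$$
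An equation *lies in* $W\subseteq\Sigma(\lambda)$ if its support belongs to $W$. Write $p|W$ for the set of equations of $p$ lying in $W$. We say that $p$ *avoids* $W$ if $p|W=\emptyset$.

A *block* is an interval $[\omega\alpha,\omega\alpha+\omega)$ of $\lambda$.

### Frames

Let $X$ be a union of at most $\aleph_1$ blocks. Let $\mathcal I$ be an ideal of subsets of $\Sigma(X)$ with at most $\aleph_1$ generators. Its members are called *guards*. For a model $M$ put
$$O_M(\mathcal I)=\Big(\bigcup(\mathcal I\cap M)\Big)\setminus M .$$
We call $(X,\mathcal I)$ a *frame* if (F0) holds and (F1)–(F3) hold for almost all $M$.

- **(F0)** The finite subsets of $\Sigma(X)$, the set $\partial X$, and the sets $\partial B$ for blocks $B\subseteq X$ are guards. Each guard contains only finitely many singletons, and only finitely many subsets of any one block.
- **(F1)** For every guard $W$ there is a guard $Z\in M$ with $W\cap M\subseteq Z$.
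- **(F2)** $O_M(\mathcal I)$ is a guard.
- **(F3)** Every $\eta\in X\setminus M$ belongs to a set $T\in M$, $T\subseteq X$, such that $\xi<\eta$ and $\{\xi,\eta\}\notin O_M(\mathcal I)$ for all $\xi\in T\cap M$.

By (F0), $\Sigma(s)$ is a guard for every finite $s\subseteq X$, and $O_M(\mathcal I)$ contains no singletons. Frames and guards always belong to $V$.

We say that $(X',\mathcal I')$ *extends* $(X,\mathcal I)$ if $X\subseteq X'$ and $\mathcal I=\{W\cap\Sigma(X):W\in\mathcal I'\}$. Then $\mathcal I\subseteq\mathcal I'$, and for $M$ containing both pairs,
$$O_M(\mathcal I')\cap\Sigma(X)=O_M(\mathcal I).\tag{3}$$
In particular, (F3) for a point $\eta\in X$ passes to the extension.

A *direction* is a decreasing sequence $\langle S_n:n<\omega\rangle$ of nonempty subsets of $X$ with the following property. For every $\xi\in S_0$ and every guard $W$, there is $n$ such that $\xi<\zeta$ and $\{\xi,\zeta\}\notin W$ for all $\zeta\in S_n$.

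Directions may belong to generic extensions. A direction has empty intersection, and it remains a direction when the frame is extended.

**Lemma 2.1.** For almost all $M$ and every $\eta\in X\setminus M$, there are sets $T_n\in M$ containing $\eta$ such that $\langle T_n\cap M:n<\omega\rangle$ is a direction.

We call this *the direction of $\eta$ over $M$*.

*Proof.* Let $T_0$ be given by (F3). Choose $T_n\in M$ decreasing and containing $\eta$, so that every set in $M$ containing $\eta$ includes some $T_n$. Each $T_n\cap M$ is nonempty by elementarity.

Given $\xi\in T_0\cap M$ and a guard $W$, take $Z$ from (F1). The pair $\{\xi,\eta\}$ is in neither $M$ nor $O_M(\mathcal I)$, so it is not in $Z$. Thus $\{\zeta\in X:\xi<\zeta,\ \{\xi,\zeta\}\notin Z\}$ includes some $T_n$. This $n$ works. ∎

## 3. Stages

A *stage* is a tuple $r=(X,\mathcal I,\mathbb B,C,\varphi,\mathcal F)$, where $C,\varphi,\mathcal F$ are $\mathbb B$-names, satisfying the following.

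- **(S1)** $(X,\mathcal I)$ is a frame, and $\mathbb B\in H(\omega_2)$ is a Boolean algebra.
- **(S2)** $C\subseteq\omega_1$. For almost all $M$, it is forced that if $\delta_M\in C$ then the generic filter is $M$-generic.
- **(S3)** For almost all $M$, every nonzero $b\in\mathbb B\cap M$ has an extension forcing $\delta_M\in C$.
- **(S4)** $\varphi$ is a system on $X$ with infinitely many free coordinates in every block.
- **(S5)** $\mathcal F$ is a family of at most $\aleph_1$ subsets of $\omega_1$, all of whose finite intersections are uncountable.

In particular, $\mathbb B$ is proper. We identify names that are forced to be equal. There is a trivial stage, with $X=\emptyset$, $\mathbb B=\{0,1\}$ and $C=\omega_1$.

Put $r'\le r$ if the following hold. Here $G$ ranges over $\mathbb B$-generic filters.

- **(E1)** The frame of $r'$ extends that of $r$, $\mathbb B$ is a regular subalgebra of $\mathbb B'$, and $\mathcal F\subseteq\mathcal F'$ is forced.
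- **(E2)** It is forced that $\varphi\setminus\varphi'$ is finite, and that $(\varphi'\setminus\varphi)|W$ is finite for every $W\in\mathcal I$.
- **(E3)** For almost all $M$: suppose $\delta_M\in C^G$, $b\in M\cap(\mathbb B'/G)$, and $W\in\mathcal I$ is disjoint from $M$. Then "$\delta_M\in C'$ and $\varphi'\setminus\varphi$ avoids $W$" can be forced below $b$ over $G$.
- **(E4)** Suppose $b\in\mathbb B'/G$, and $\langle S^j_n:n<\omega\rangle\in V[G]$, for $j<m$, are finitely many directions for $(X,\mathcal I)$. Then there are a finite set $e$ of equations and a number $n$ with the following property. For all $J\in\mathcal I$ and all $\xi_j\in S_n^j$, the following can be forced below $b$ over $G$:

  > $e\subseteq\varphi'$, and every member of $(\varphi'\setminus(\varphi\cup e))|J$ is a zero equation whose head is not among the $\xi_j$.

**Remark 3.1.** Let $d$ be a finite set of equations and $p=\varphi'\triangle d$. If $b$ decides $d\cap p$, then (E4) also holds for $b$ with $p$ in place of $\varphi'$: replace $e$ by $(e\setminus d)\cup(d\cap p)$. We may further add to $e$ finitely many equations that $b$ forces into $p$.

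**Lemma 3.2.** The relation $\le$ is a preorder.

*Proof.* Only the transitivity of (E3) and (E4) needs proof. Let $r''\le r'\le r$ and $b\in\mathbb B''/G$.

For (E3), use the elementarity of $M[G]$ to find $c\in M\cap(\mathbb B'/G)$ all of whose nonzero extensions in $\mathbb B'$ are compatible with $b$. Apply (E3) to $c$ to get a $\mathbb B'$-generic $G'\supseteq G$. Then apply (E3) to $b$ over $G'$.

For (E4), strengthen $b$ to decide $d=\varphi'\setminus\varphi''$. Take $G'\supseteq G$ with $b\in\mathbb B''/G'$, and obtain witnesses $e_2,n_2$ for $r''\le r'$. Some $c\in G'$ forces over $V[G]$ that $b$ is in the quotient and that these witnesses work. Apply (E4) to $c$ to obtain $e_1,n_1$. Then $(e_1\setminus d)\cup e_2$ and $\max(n_1,n_2)$ work for $b$, by applying the two conclusions in succession. ∎

Fix clubs witnessing all occurrences of "almost all" above. A model is *suitable* for a countable set of stages if it contains each of them and belongs to the clubs for those stages and their comparable pairs.

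**Lemma 3.3.** Let $r$ be a stage, and let $r'$ be a tuple satisfying (E1)–(E4) relative to $r$. Then $r'$ satisfies (S3), and every block of $X$ has infinitely many $\varphi'$-free coordinates.

*Proof.* Given a nonzero $b\in\mathbb B'\cap M$, apply (S3) to a reduction of $b$ in $\mathbb B\cap M$. Then apply (E3) with $W=\emptyset$. This proves (S3) for $r'$.

By (F0), the tails of the set of $\varphi$-free coordinates of a block form a direction. Apply (E4) to this direction and any $b$. For any $\xi_0\in S_n$ which is not a head in $e$, take $J=\Sigma(\{\xi_0\})$. Then $\xi_0$ can be forced below $b$ to remain free. The claim follows by density. ∎

**Lemma 3.4.** Let $r'\le r$, and let $M_0\in\dots\in M_k$ be suitable for $r,r'$. Suppose that $\delta_{M_i}\in C^G$ for all $i$, that $b\in M_0\cap(\mathbb B'/G)$, and that $W\in\mathcal I$ is disjoint from $M_0$. Then "$\delta_{M_i}\in C'$ for all $i$, and $\varphi'\setminus\varphi$ avoids $W$" can be forced below $b$ over $G$.

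*Proof.* For $k=0$ this is (E3). Otherwise take a guard $Z\in\mathcal I\cap M_1$ covering $W\cap M_1$. Subtracting $M_0$, we may assume that $Z\cap M_0=\emptyset$. Apply (E3) to $M_0,b,Z$. By the elementarity of $M_1[G]$, the resulting condition can be chosen in $M_1$. Continue by induction with $M_1,\dots,M_k$ and $W\setminus Z$. ∎

**Lemma 3.5.** Among any $\aleph_3$ stages, there are two that have the same algebra and a common extension with that algebra. Also, any block can be added to the domain of a stage by passing to an extension.

*Proof.* By GCH we may assume that the domains form a $\Delta$-system with root $R$. In Case A, after discarding $\aleph_2$ stages, $R$ is an initial segment of every domain. In both cases, an equation on a domain whose head is in $R$ has its support contained in $R$.

A frame is determined by the guards consisting of subsets of its domain. Since $2^{\aleph_1}=\aleph_2$, there are two stages $r_0,r_1$ with the same $\mathbb B,C,\mathcal F$, such that the order isomorphism $X_0\to X_1$ fixes $R$, matches these guards, and takes $\varphi_0$ to $\varphi_1$.

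Use the domain $X_0\cup X_1$, the ideal generated by $\mathcal I_0\cup\mathcal I_1$, and the system $\varphi_0\cup\varphi_1$. If $W\in\mathcal I_1$, then its members contained in $R$ form a set in $\mathcal I_0$, and the rest of $W\cap\Sigma(X_0)$ is contained in $\partial X_0$. The same holds symmetrically. So both frames are extended, and (F0)–(F3) follow from the corresponding properties of the two parts. The equations added to $\varphi_i$ have heads outside $X_i$, so (E2)–(E4) are trivial.

To add a new block $B$, form the same union with the empty system on $B$ and the ideal generated by $\partial B$ and the finite sets. ∎

## 4. Limits

Let $\langle r_\beta:\beta<\rho\rangle$ be a decreasing sequence of stages, where $\rho\le\omega_1$ is a limit ordinal. Put $X_\rho=\bigcup_\beta X_\beta$. We construct a lower bound whenever $\rho$ is countable, and for suitably built sequences when $\rho=\omega_1$.

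### 4.1. The limit forcings

An *approximation* is a tuple $t=(\beta,b,d,W)$ such that:

- $\beta<\rho$, $0\ne b\in\mathbb B_\beta$, and $W\in\mathcal I_\beta$;
- $d$ is a finite set of equations on $X_\beta$;
- $b$ forces that $p_t:=\varphi_\beta\triangle d$ is a system.

Put $t'\le t$ if $\beta'\ge\beta$, $b'\le b$, $W'\supseteq W$, and $b'$ forces that $p_t\subseteq p_{t'}$ and that $p_{t'}\setminus p_t$ avoids $W$. Let $\mathbb A$ be this forcing.

We can *raise* $t$ to any index $\beta'>\beta$, below any nonzero $b'\le b$ in $\mathbb B_{\beta'}$. To do so, add to $p_t$ every equation of $\varphi_{\beta'}$ which does not lie in $W$ and whose head is $p_t$-free. Call the result $p'$. Every member of $p'\triangle\varphi_{\beta'}$ is one of the following:

1. a member of $d\cup(\varphi_\beta\setminus\varphi_{\beta'})$;
2. an equation of $\varphi_{\beta'}$ with the same head as such a member;
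3. a member of $(\varphi_{\beta'}\setminus\varphi_\beta)|W$.

So $p'\triangle\varphi_{\beta'}$ is finite, and we strengthen $b'$ to decide it.

If $\rho=\omega_1$, we force with $\mathbb A$.

If $\rho<\omega_1$, we add side conditions. Let $N$ be any model suitable for $\{r_\beta:\beta<\rho\}$. Choose a chain $\langle M_\alpha:\alpha<\omega_1\rangle$ of suitable models with $M_0=N$. The forcing $\mathbb L$ consists of the pairs $(t,a)$ such that:

- $t=(\beta,b,d,W)\in\mathbb A$, and $a$ is a nonempty finite set of models from the chain;
- $b$ forces $\delta_{M'}\in C_\beta$ for every $M'\in a$;
- $d\subseteq\min a$, where $\min a$ is the smallest model in $a$.

Put $(t',a')\le(t,a)$ if $t'\le t$, $a'\supseteq a$ and $\min a'=\min a$.

Conditions of $\mathbb L$ can also be raised to any $\beta'$. Let $M'=\min a$, and cover $W\cap M'$ by a guard $Z\in\mathcal I_\beta\cap M'$. Over a generic containing $b$, apply Lemma 3.4 to the models in $a$, the condition $1$, and the guard $W\setminus Z$. The resulting $\mathbb B_{\beta'}$-generic is $M'$-generic. Hence the finite sets $\varphi_\beta\setminus\varphi_{\beta'}$ and $(\varphi_{\beta'}\setminus\varphi_\beta)|Z$ are contained in $M'$, as are the equations of $\varphi_{\beta'}$ with heads in $M'$. Thus $p'\triangle\varphi_{\beta'}\subseteq M'$, as required.

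In either forcing, $b$ can be strengthened freely within $\mathbb B_\beta$. Every nonzero element of $\mathbb B_\beta$ is above the $b$ of some condition; for $\mathbb L$, apply (S3) to a model of the chain containing that element. Together with raising, this shows that the $\mathbb B_\beta$ embed regularly and coherently in the completion of the limit forcing. A condition of index $\beta\ge\gamma$ is compatible with a generic $G\subseteq\mathbb B_\gamma$ exactly when its $b$ is.

Guards can be enlarged freely, so the limit forcing has a dense subset of size at most $\aleph_1$. Let $\mathbb B_\rho$ be a dense subalgebra of the completion, of size at most $\aleph_1$, containing every $\mathbb B_\beta$. For countable $\rho$, also put into it the Boolean value $\Omega_\rho$ of "$\min a=N$". Rename its new elements so that $\mathbb B_\rho\in H(\omega_2)$. We identify generics for $\mathbb B_\rho$ with generics for the limit forcing.

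Let $\varphi_\rho$ be the union of the $p_t$ along the generic filter, and let $\mathcal F_\rho=\bigcup_\beta\mathcal F_\beta$. A condition with approximation $t$ forces that $p_t\subseteq\varphi_\rho$ and that $\varphi_\rho\setminus p_t$ avoids $W$. So (E2) holds relative to every $r_\gamma$, by density.

So does (E4). Given a condition of index $\beta\ge\gamma$, strengthen $b$ to decide $d\cap p_t$, and apply Remark 3.1 to $r_\beta\le r_\gamma$. For given $J$ and $\xi_j$, strengthen $b$ as provided there and add $J$ to the guard.

In view of Lemma 3.3, it remains to define $\mathcal I_\rho$ and $C_\rho$, to check that we get a frame extending the earlier ones, and to prove (S2) and (E3).

### 4.2. Countable limits

**Lemma 4.1.** If $\rho<\omega_1$, the construction yields a stage $r_\rho$ below every $r_\beta$.

*Proof.* Put $O_\alpha=\bigcup_{\beta<\rho}O_{M_\alpha}(\mathcal I_\beta)$. Let $\mathcal I_\rho$ be generated by $\bigcup_\beta\mathcal I_\beta$, $\partial X_\rho$, and the sets $O_\alpha$ for $\alpha<\omega_1$. By (3) and (F2), this extends each earlier frame, and (F0) follows. Let $C_\rho$ consist of the ordinals $\delta_{M'}$ such that $M'\in a\setminus\{\min a\}$ for some $(t,a)$ in the generic.

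Let $M$ be suitable and contain the whole construction. Put $\delta=\delta_M$.

*Frame axioms.* It suffices to check (F1) on generators. The old guards satisfy it, and $\partial X_\rho$ and the $O_\alpha$ for $\alpha<\delta$ belong to $M$. For $\alpha\ge\delta$, (1) gives $O_\alpha\cap M\subseteq\partial X_\rho$.

Also by (1), every old guard in $M$ is contained in an old guard in $M_\delta$. Hence $O_M(\mathcal I_\rho)\subseteq O_\delta\cup\partial X_\rho$, which proves (F2). Property (F3) follows from (3).

*(S2).* Let $D\in M$ be dense open, and let $(t,a)\in D$ with $M_\delta\in a\setminus\{\min a\}$. Write $t=(\beta,b,d,W)$. Then $\beta,d,\min a\in M$. Any $\mathbb B_\beta$-generic $G$ containing $b$ is $M$-generic. By the elementarity of $M[G]$, there is
$$((\beta,\bar b,d,\bar W),\bar a)\in D\cap M\quad\text{with }\bar b\in G\text{ and }\min\bar a=\min a .$$
Then $((\beta,b\wedge\bar b,d,W\cup\bar W),a\cup\bar a)$ is a common extension.

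*(E3).* Let $G\subseteq\mathbb B_\gamma$ be generic with $\delta\in C_\gamma$, and let $W^*\in\mathcal I_\gamma$ be disjoint from $M$. By elementarity, it suffices to consider $(t,a)\in M$ compatible with $G$, where $t=(\beta,b,d,W)$ and $\beta\ge\gamma$. Apply (E3) for $r_\beta\le r_\gamma$ to get $b'\le b$, and put
$$t'=(\beta,b',d,W\cup W^*).\tag{4}$$
Since $d\subseteq M$, the condition $(t',a\cup\{M_\delta\})$ is as required. ∎

### 4.3. Limits of length ω₁

A *fusion sequence* consists of a decreasing sequence $\langle r_\beta:\beta<\omega_1\rangle$ and a chain $\langle N_\beta:\beta<\omega_1\rangle$ such that:

- $N_{\beta+1}$ is suitable for $\{r_\gamma:\gamma\le\beta\}$;
- for limit $\delta$, the stage $r_\delta$ is given by Lemma 4.1 with $N=N_\delta$.

At a limit $\delta$, the model $N_\delta$ is suitable because clubs are closed. So a fusion sequence can be built with arbitrary choices of $r_0$ and of each $r_{\beta+1}\le r_\beta$.

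Write $\mathbb L_\delta$ for the forcing used at a limit $\delta$, and put
$$O^\delta=\bigcup_{\beta<\delta}O_{N_\delta}(\mathcal I_\beta)\in\mathcal I_\delta,\qquad m_\delta=(\delta,\Omega_\delta,\emptyset,O^\delta)\in\mathbb A .$$

**Lemma 4.2.** For a fusion sequence, $\mathbb A$ yields a stage $r_{\omega_1}$ below every $r_\beta$.

*Proof.* Write $X=X_{\omega_1}$. Let $\mathcal I=\mathcal I_{\omega_1}$ be generated by $\bigcup_\beta\mathcal I_\beta$ and $\partial X$. This extends the earlier frames and satisfies (F0). Let $C_{\omega_1}$ be the set of limit $\delta$ such that $m_\delta$ is in the generic.

Almost every $M$ contains the whole construction and is suitable for $\{r_\beta:\beta<\delta\}$, where $\delta=\delta_M$. Fix such an $M$. By (1), we have $\delta_{N_\delta}=\delta$ and
$$X\cap M\subseteq X_\delta\cap N_\delta,\qquad \mathbb B_\beta\cap M\subseteq N_\delta\ \ (\beta<\delta),\qquad O_M(\mathcal I)\subseteq O^\delta\cup\partial X.\tag{5}$$

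*Frame axioms.* Property (F2) follows from (5).

For (F1), let $W\in\mathcal I$. Then $W\cap M\subseteq W\cap\Sigma(X_\delta)\in\mathcal I_\delta$, so it suffices to consider the generators of $\mathcal I_\delta$. Those from earlier frames satisfy (F1). By (5), the others meet $M$ only inside $\partial X$.

For (F3), points of $X_\delta$ are handled by (3). If $\eta\in X\setminus X_\delta$, let $\zeta$ be the least ordinal of $M$ above $\eta$. Then $T=X\cap\zeta$ works, since $O^\delta\subseteq\Sigma(X_\delta)$.

*(E3).* Starting from $t\in M$, obtain $t'$ as in (4). Then $(t',\{N_\delta\})$ belongs to $\mathbb L_\delta$ and is compatible with $G$. Take $c\in\mathbb B_\delta/G$ below it. The approximation $(\delta,c,\emptyset,W\cup W^*\cup O^\delta)$ extends both $t'$ and $m_\delta$, as required.

*(S2).* Let $D\in M$ be dense open in $\mathbb A$, and let $t=(\beta,b,d,W)\in D$ extend $m_\delta$. We find $\bar t\in D\cap M$ compatible with $t$. The plan is to reflect $t$ into $M$, put almost all of the reflected system into $\varphi_\delta$, and use (E4) to keep later equations out of the reflected guard.

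**Step 1: preparation.** Write $p=p_t$. Since $t\le m_\delta$, the condition $b$ forces that $\varphi_\delta\subseteq p$. By (5), it also forces:

$$\text{Every equation of }p\setminus\varphi_\delta\text{ lying in a guard from }M\text{ belongs to }M.\tag{6}$$

Let $s=\{\eta\in M:\{\eta\}\in W\}$. Let $\{\eta_j\}$, for $j<m$, be the other singletons in $W$. Strengthen $b$ to decide $d\cap p$ and the set $e_s$ of equations of $p$ with heads in $s$.

The directions $\langle T^j_n\cap M:n<\omega\rangle$ of the $\eta_j$ over $M$ are directions for the frame of $r_\delta$. Apply Remark 3.1 to $r_\beta\le r_\delta$. We obtain a finite $e\supseteq e_s$, a number $n$, and a condition $(u,a)\in\mathbb L_\delta$ such that every generic $G\ni(u,a)$ has the following property.

> **(∗)** For all $J\in\mathcal I_\delta$ and $\xi_j\in T_n^j\cap M$, it can be forced below $b$ over $G$ that $e\subseteq p$ and that every member of $(p\setminus(\varphi_\delta\cup e))|J$ is a zero equation whose head is not among the $\xi_j$.

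Since $b\le\Omega_\delta$, we have $\min a=N_\delta$. Write $u=(\gamma,b_u,d_u,W_u)$. By (F0) and (F1), there is $J\in\mathcal I_\gamma\cap M$ such that $W_u\cap M\subseteq J$, and such that $\Sigma(\{\eta\})\subseteq J$ whenever $\{\eta\}\in J$. Enlarge $W_u$ to $W_u\cup J$.

**Step 2: reflection.** Take a generic $G\ni(u,a)$. Take a $\mathbb B_\beta$-generic $G^1\supseteq G$ given by (∗) for this $J$. Put $g=G\cap\mathbb B_\gamma$. Since $N_\delta\in a$, we have $\delta\in C_\gamma$, so $g$ is $M$-generic.

In $V[G^1]$ we have $p_u\subseteq\varphi_\delta\subseteq p$, and $\varphi_\delta\setminus p_u$ avoids $J$. So
$$z=(p\setminus p_u)|J$$
is finite by (E2), and is contained in $M$ by (6). Moreover:

$$p_u\cup e\cup z\text{ is a system, and }z\setminus e\text{ consists of zero equations with heads outside }s.\tag{7}$$

Statement (7) depends only on $g$.

By the elementarity of $M[g]$, there is $\bar t=(\bar\beta,\bar b,\bar d,\bar W)\in D\cap M$ with the following properties, where $\bar p=p_{\bar t}$:

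- $\bar\beta>\gamma$ and $\bar b\in\mathbb B_{\bar\beta}/g$;
- $\bar b$ forces that $p_u\cup(e\cap M)\subseteq\bar p$ and that $(\bar p\setminus p_u)|J=z$;
- the singletons in $\bar W$ are the $\{\eta\}$ for $\eta\in s$, together with singletons $\{\xi_j\}$ where $\xi_j\in T^j_n$ for $j<m$.

Indeed, $t$ has these properties once $b$ is strengthened within $G^1$, and all the parameters belong to $M[g]$.

**Step 3: putting $\bar p\setminus z$ into $\varphi_\delta$.** The guard $W_u\setminus J$ is disjoint from $M$, and $\bar b\in N_\delta$. Apply Lemma 3.4 over $g$ to $r_{\bar\beta}\le r_\gamma$, the models in $a$, the condition $\bar b$, and this guard. Let $c\le\bar b\wedge b_u$ be a resulting condition in $\mathbb B_{\bar\beta}/g$, and put
$$u'=(\bar\beta,\ c,\ \bar d\triangle z,\ W_u\cup\bar W).$$
Then $p_{u'}=\bar p\setminus z\supseteq p_u$. The set $p_{u'}\setminus p_u$ avoids $J$ by the choice of $\bar t$. It avoids $W_u\setminus J$ by the choice of $c$, because $\bar d,d_u,z\subseteq M$. Finally, $\bar d\triangle z\subseteq N_\delta$ by (5). So $(u',a)\le(u,a)$ in $\mathbb L_\delta$.

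**Step 4: amalgamation.** Take a generic $G'\supseteq g$ containing $(u',a)$. Take a $\mathbb B_\beta$-generic $G^2\supseteq G'$ given by (∗) for $J\cup\bar W$ and the $\xi_j$ of Step 2. Then $b,\bar b\in G^2$. In $V[G^2]$ we have $\bar p\setminus z\subseteq\varphi_\delta\subseteq p$. Also, $\varphi_\delta\setminus\bar p$ avoids $\bar W$, and $\varphi_\delta\setminus p_u$ avoids $J$.

First, $p\setminus\bar p$ avoids $\bar W$. Suppose that $f\in p\setminus\bar p$ lies in $\bar W$. Then $f\notin\varphi_\delta$, so $f\in M$ by (6), and hence $f\notin e$. By (∗), $f$ is a zero equation whose head is not among the $\xi_j$. Its head is therefore in $s$. But then $f\in e_s\subseteq e$, a contradiction.

Next, let $f\in\bar p\setminus p$. Then $f\in z\setminus e$, so $f$ is $x_\eta=0$ for some $\eta\in M\setminus s$. In particular, $f$ does not lie in $W$. Suppose that some $f'\in p$ has head $\eta$. Then $f'$ lies in $J$, so either it belongs to $p_u\cup e$ or it is a zero equation. By (7), in each case $f'=f$, a contradiction.

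Thus $p\cup\bar p$ is a system differing finitely from $\varphi_\beta$. Its new part over $p$ avoids $W$, and its new part over $\bar p$ avoids $\bar W$. Take a member of $G^2$ below $b\wedge\bar b$ that forces these facts and decides the finite difference. Together with the guard $W\cup\bar W$, it gives a common extension of $t$ and $\bar t$. ∎

## 5. Successor steps

We regard a function $2^s\to2$, where $s\subseteq\lambda$ is finite, as a function on $2^\lambda$.

**Proposition 5.1.** Let $r$ be a stage. Let $p$ name a system on $X$ with $p=^*\varphi$. For $\alpha<\omega_1$, let $h_\alpha$ name a function $2^{s_\alpha}\to2$, where $s_\alpha\subseteq X$ is finite.

**(a)** There is $r'\le r$ forcing the following: $p\subseteq\varphi'$, and if uncountably many $h_\alpha$ take the value $1$ somewhere on $[p]$, then uncountably many are constantly $1$ on $[\varphi']$.

**(b)** In Case A, there is $r'\le r$ forcing the following: $p\subseteq\varphi'$, and for some $A\in\mathcal F'$ and $\varepsilon<2$, every $h_\alpha$ with $\alpha\in A$ is constantly $\varepsilon$ on $[\varphi']$.

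### 5.1. Forcing with cubes

Work in $V[G]$, where $G\subseteq\mathbb B$ is generic. Let $F$ be the set of $p$-free coordinates in $X$.

A *cube* is a triple $k=(s,c,W)$, where $s\subseteq F$ is finite, $c$ is a system on $s$, and $W$ is a guard without singletons. Put $(s',c',W')\le(s,c,W)$ if all three components grow, and $c'\setminus c$ avoids $W$ and has no head in $s$. Let $Q(k)$ be the set of subsets of $s$ whose characteristic functions solve $c$.

A set $\mathbb K$ of cubes is *admissible* if it satisfies the following.

- **(K1)** $(\emptyset,\emptyset,\emptyset)\in\mathbb K$. If $k\in\mathbb K$ and $k'$ is a cube with $Q(k')\subseteq Q(k)$, then $k'\in\mathbb K$.
- **(K2)** Let $k=(s,c,W)\in\mathbb K$, and let $\langle S_n^j:n<\omega\rangle$, for $j<m$, be directions. Then there are $n$ and $k^*=(s^*,c^*,W)\le k$ in $\mathbb K$ such that $c^*\setminus c$ consists of constant equations and the following holds. For every guard $J$ and all $\xi_j\in S^j_n$, there is $(s',c',W')\le k^*$ in $\mathbb K$ such that $F\cap\{\xi_j:j<m\}\subseteq s'$, and $c'\setminus c^*$ avoids $J$ and has no head among the $\xi_j$.

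When applying (K2), we increase $n$ so that every $S^j_n$ is disjoint from $s^*$.

**Lemma 5.2.** Let $\mathbb K$ name an admissible set, and let $\psi$ be the union of the systems $c$ in its generic filter. There is a stage $r'\le r$ with the same frame and the same $\mathcal F$, whose algebra is equivalent to $\mathbb B*\mathbb K$ and whose system is $p\cup\psi$.

*Proof.* The iteration has a dense subset of size at most $\aleph_1$, so we can choose $\mathbb B'$ as in Section 4.1.

We can *impose* a guard $J$ on a cube $(s,c,W)$. For each $\eta\in F\setminus s$ with $\{\eta\}\in J$, add $\eta$ to $s$ and $x_\eta=0$ to $c$. Then add the pairs in $J$ to $W$. This does not change $Q$, and afterwards no equation lying in $J$ can be added. So (E2) holds by density. Property (E4) follows from (K2) by imposing $J$, with $e=(p\setminus\varphi)\cup c^*$.

Fix in $V$ a chain $\langle M_\alpha\rangle$ of models suitable for $r$. Put
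$$C'=\{\delta\in C:\psi\text{ avoids }O_{M_\delta}(\mathcal I)\}.$$
Let $M$ be suitable and contain all of this. Put $O=O_M(\mathcal I)$, and suppose $\delta_M\in C^G$. By (1), $\delta_M\in C'$ if and only if $\psi$ avoids $O$.

*(E3).* Let $k=(s,c,W)\in\mathbb K\cap M$. Let $W^*$ be a guard disjoint from $M$, with singletons $\{\eta_j\}$ for $j<m$.

Call an $m$-tuple *harmless* if, for every guard $J$ without singletons, there is $(s',c',W')\le k$ in $\mathbb K$ such that $s'$ contains the tuple's entries from $F$, and $c'\setminus c$ avoids $J$ and has no head in the tuple.

Apply (K2) to the directions of the $\eta_j$ over $M$. For some $n$, all tuples in $\prod_j(T^j_n\cap M)$ are harmless. By the elementarity of $M[G]$, so are all tuples in $\prod_jT^j_n$, including $\langle\eta_j\rangle$. Use this with $J$ consisting of $O$ and the pairs in $W^*$, and then add $J$ to the guard. Since $c$ and $p\setminus\varphi$ are contained in $M$, the resulting cube is as required.

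*(S2).* If $\psi$ avoids $O$, the generic contains a cube whose system avoids $O$ and whose guard includes $O$. So it suffices to show the following. If $D\in M[G]$ is dense open, $k=(s,c,W)\in D$, and $c$ avoids $O$, then $k$ is compatible with a member of $D\cap M$.

Put $c_0=c\cap M$. Since $c$ avoids $O$, the set $c\setminus c_0$ avoids every guard in $M$. In particular, it has no head in $M$. List $s\setminus M$ as $\eta_j$ for $j<m$. Apply (K2) to $k$ and their directions over $M$, obtaining $k^*$ and $n$. Cover $W\cap M$ by a guard $Z\in M$.

By elementarity, there is $\bar k=(\bar s,\bar c,\bar W)\in D\cap M$ such that:

- $\bar s=(s\cap M)\cup\{\xi_j:j<m\}$, where $\xi_j\in T_n^j$;
- $c_0\subseteq\bar c$, and $\bar c\setminus c_0$ avoids $Z$ and has all its heads among the $\xi_j$.

Take $k'=(s',c',W')$ from (K2) for $J=\bar W$ and these $\xi_j$. Then $(s',c'\cup\bar c,W'\cup\bar W)$ is a cube, and it belongs to $\mathbb K$ by (K1).

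It extends $k$, because $\bar c\setminus c_0$ avoids $W$ and has no head in $s$. It extends $\bar k$, because each of $c\setminus c_0$, $c^*\setminus c$ and $c'\setminus c^*$ avoids $\bar W$ and has no head in $\bar s$.

Lemma 3.3 supplies (S3) and (S4). ∎

*Proof of Proposition 5.1(a).* Suppose that uncountably many $h_\alpha$ take the value $1$ on $[p]$. For each of them, choose a finite partial function $\sigma_\alpha$ on $F$ such that $h_\alpha$ is constantly $1$ on $[p\cup\sigma_\alpha]$. Thin out to an uncountable $\Delta$-system on whose root the $\sigma_\alpha$ agree, and add their common part to $p$. The remaining parts have disjoint domains.

The set of all cubes is admissible, with $k^*=k$ and $c'=c$ in (K2). Apply Lemma 5.2 to it. By density, $\psi$ includes uncountably many of the remaining parts. ∎

### 5.2. Proof of Proposition 5.1(b)

In $V[G]$, extend $\mathcal F$ to a uniform ultrafilter $U$ on $\omega_1$. Let $\Gamma=[F]^{<\omega}$, a group under symmetric difference, written $+$. For finite $E$, let $\Gamma_E$ be the subgroup of sets disjoint from $E$.

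For $g\in\Gamma$, let $x^g$ be the solution of $p$ whose free coordinates are $1$ exactly on $g$. Put
$$h(g)=\lim_{\alpha\to U}h_\alpha(x^g).$$

The ultrafilters on $\Gamma$ containing every $\Gamma_E$ form a compact right topological semigroup $\mathcal S$, with addition given by
$$\lim_{g\to\mathsf u+\mathsf v}f(g)=\lim_{u\to\mathsf u}\ \lim_{v\to\mathsf v}f(u+v).$$
Fix an idempotent $\mathsf e$ in a minimal left ideal of $\mathcal S$. For every $\mathsf u\in\mathcal S$ there is $\mathsf w\in\mathcal S$ with $\mathsf w+\mathsf u+\mathsf e=\mathsf e$. Put
$$h^*(g)=\lim_{v\to\mathsf e}h(g+v),\qquad\varepsilon=h^*(\emptyset).$$

Call a subset of $\Gamma$ *pure* if $h^*$ is constantly $\varepsilon$ on it. Let $\mathbb K$ be the set of cubes $k$ such that, for every finite $E$, some $v\in\Gamma_E$ makes $Q(k)+v$ pure. Clearly (K1) holds, and $k\in\mathbb K$ whenever $Q(k)$ is pure.

Fix $k=(s,c,W)\in\mathbb K$, and write $Q=Q(k)$. For $v\in\Gamma_s$, let
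$$k_v=(s\cup v,\ c\cup\{x_\xi=1:\xi\in v\},\ W).$$
Then $Q(k_v)=Q+v$.

**Claim 1.** There are a finite $K\subseteq\Gamma_s$ and a finite $E\supseteq s\cup\bigcup K$ such that, for every $u\in\Gamma_E$, some $w\in K$ makes $Q+w+u$ pure.

*Proof.* Otherwise some $\mathsf u\in\mathcal S$ contains the set $\{u:Q+w+u\text{ is not pure}\}$ for every $w\in\Gamma_s$. Take $v\in\Gamma_s$ with $Q+v$ pure, and take $\mathsf w$ with $\mathsf w+\mathsf u+\mathsf e=\mathsf e$. Then for every $g$,
$$h^*(g)=\lim_{w\to\mathsf w}\ \lim_{u\to\mathsf u}h^*(g+w+u).$$
Since $Q$ is finite, there is $w\in\Gamma_s$ such that $Q+v+w+u$ is pure for $\mathsf u$-almost all $u$. This contradicts the choice of $\mathsf u$. ∎

**Claim 2.** (K2) holds.

*Proof.* Suppose that it fails for $k$ and the directions $\langle S_n^j\rangle$, $j<m$. Then $m>0$. For every $v$ with $k_v\in\mathbb K$ and every $n$, there are $J$ and $\xi_j\in S_n^j$ showing that $k^*=k_v$ and $n$ do not work.

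Recursively, for $i<\omega$, choose $v_i$ with $k_{v_i}\in\mathbb K$, and such a counterexample $J_i,\langle\xi_i^j:j<m\rangle$ for $k_{v_i}$. By taking $n$ large at each step, arrange that:

- $\xi_i^j$ is outside $E\cup v_i$ and outside all earlier tuples;
- for $i<i'$, we have $\xi^j_i<\xi^j_{i'}$, and neither $\{\xi^j_{i'}\}$ nor $\{\xi_i^j,\xi_{i'}^j\}$ belongs to $W\cup J_i$.

By bookkeeping, arrange also that every $v\in\Gamma_s$ with $k_v\in\mathbb K$ and $v\subseteq E\cup\{\xi_i^j:i<\omega,\ j<m\}$ equals $v_i$ for infinitely many $i$.

Call $(i,j)$ *active* if $\xi_i^j\in F$ and $\xi_i^j\ne\xi_i^{j'}$ for all $j'<j$. Regard nodes of $2^{<\omega}$ as extended by zeros. For $\vec y\in(2^{<\omega})^m$ put
$$u(\vec y)=\{\xi_i^j:(i,j)\text{ is active and }y_j(i)=1\}\in\Gamma_E .$$
Colour $\vec y$ by some $w\in K$ for which $Q+w+u(\vec y)$ is pure. Let $w$, $l$ and $\vec y^{\,*}$ be given by the Halpern–Läuchli theorem. Put $v=w+u(\vec y^{\,*})$.

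For every $i\ge l$ there are nodes $y_j^0,y_j^1$, for $j<m$, such that:

- $y^b_j$ extends $y_j^*$, is zero on $[l,i)$, and has value $b$ at $i$;
- all tuples $\langle y_j^{b_j}:j<m\rangle$ have colour $w$.

Taking all $b_j=0$, we see that $Q+v$ has a pure translate by a set of coordinates $\xi^j_{i'}$ with $i'>i$. Since $i$ can be arbitrarily large, $k_v\in\mathbb K$.

Now fix $i\ge l$ with $v_i=v$, together with the corresponding nodes $y_j^b$. Extend $k_v$ to a cube $k'$ as follows. For each active $(i,j)$, add $\xi_i^j$ as a free coordinate. For each active $(i',j)$ such that $i'>i$ and at least one of $y_j^0(i')$, $y_j^1(i')$ is $1$, add the coordinate $\xi^j_{i'}$ and the equation
$$x_{\xi^j_{i'}}=y_j^{b_j}(i'),\qquad\text{where }b_j=\begin{cases}x_{\xi_i^j}&\text{if }(i,j)\text{ is active},\\0&\text{otherwise}.\end{cases}$$
The right side is a function of at most one bit, so this is a constant equation or a link.

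The new equations avoid $W\cup J_i$, and have no head in $s\cup v$ or among the $\xi^j_i$. Every member of $Q(k')$ belongs to one of the pure sets $Q+w+u(\langle y_j^{b_j}\rangle)$. So $k'\in\mathbb K$, contradicting the choice of the $i$-th counterexample. ∎

Apply Lemma 5.2 to $\mathbb K$. Let $A$ be the set of $\alpha$ such that $h_\alpha$ is constantly $\varepsilon$ on $[\varphi']$. We show that $A$ meets every $Y\in U$.

Given $k\in\mathbb K$, take $v_0\in\Gamma_s$ with $Q+v_0$ pure. Since $\mathsf e$ is idempotent, for $\mathsf e$-almost all $v_1\in\Gamma_s$, both $h$ and $h^*$ are constantly $\varepsilon$ on $Q+v_0+v_1$. Fix such a $v_1$ and put $v=v_0+v_1$. Then $k_v\in\mathbb K$.

Choose $\alpha\in Y$ with $h_\alpha(x^g)=\varepsilon$ for all $g\in Q+v$. The restriction of $h_\alpha$ to $[p]$ depends on finitely many coordinates in $F$. Extend $k_v$ by setting those outside $s\cup v$ to zero. This cube forces $\alpha\in A$.

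Since $U$ is uniform, $A\cap Y$ is uncountable for every $Y\in U$. So we may put $\mathcal F'=\mathcal F\cup\{A\}$. ∎

## 6. Proof of Theorems A and B

### 6.1. The intermediate model

Let $\mathbb Q$ consist of the pairs $(r,b)$, where $r$ is a stage and $0\ne b\in\mathbb B_r$, ordered coordinatewise. Let $\mathbf G$ be $\mathbb Q$-generic, and put $V_1=V[\mathbf G]$. Write $r\in\mathbf G$ for $(r,1)\in\mathbf G$. For such $r$, the set $G_r=\{b:(r,b)\in\mathbf G\}$ is $\mathbb B_r$-generic over $V$.

By Lemma 3.5, $\mathbb Q$ is $\aleph_3$-c.c., and the domains $X_r$ for $r\in\mathbf G$ cover $\lambda$.

**Lemma 6.1.** Every function $f:\omega_1\to V$ in $V_1$ belongs to $V[G_r]$ for some $r\in\mathbf G$. Consequently $\mathbb Q$ preserves cofinalities, $2^{\aleph_1}=\aleph_2$ in $V_1$, and $\lambda^{\aleph_0}$ and $\lambda^{\aleph_1}$ are unchanged.

*Proof.* Fix a name for $f$, and build a fusion sequence below any given stage. By bookkeeping, treat each pair $(b,\alpha)$, with $0\ne b\in\bigcup_\beta\mathbb B_\beta$ and $\alpha<\omega_1$, at a step $\gamma$ such that $b\in\mathbb B_\gamma$. At that step choose $(r_{\gamma+1},b')\le(r_\gamma,b)$ deciding $f(\alpha)$.

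By raising, for each $\alpha$ the approximations lying below one of these $b'$ are dense in $\mathbb A$. So $r_{\omega_1}$ forces $f\in V[G_{r_{\omega_1}}]$.

Each $\mathbb B_r$ is proper and has size at most $\aleph_1$. So $\omega_1$ and $\omega_2$ are preserved, and the chain condition preserves the other regular cardinals. Every subset of $\omega_1$ in $V_1$ is obtained by evaluating a name from $H(\omega_2)^V$ with $\bigcup_rG_r$, so there are $\aleph_2$ of them. Finally, every set of ordinals of size $\aleph_0$ or $\aleph_1$ is covered by a ground model set of the same size. This gives the last assertion. ∎

### 6.2. The final forcing

In $V_1$, let $\mathbb P$ be the set of systems $p$ with $p=^*\varphi_r$ for some $r\in\mathbf G$. Put $q\le p$ if $[q]\subseteq[p]$.

If $p$ is a system and $p\setminus\varphi_r$ is finite, then adding the equations of $\varphi_r$ with unused heads gives a system $=^*\varphi_r$. In particular, for all sufficiently strong $r\in\mathbf G$, a given condition is contained in a system on $X_r$ which is $=^*\varphi_r$.

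The forcing $\mathbb P$ is $\aleph_3$-c.c. Indeed, since $2^{\aleph_1}=\aleph_2$, the $\Delta$-system argument of Lemma 3.5 finds, among any $\aleph_3$ conditions, two whose union is a system. That union extends to a condition.

Any finitely many coordinates can be made constant on $[p]$ by fixing finitely many free coordinates. So $\mathbb P$ adds a point $x\in2^\lambda$ solving every system in the generic filter.

The restrictions of $x$ to the blocks are distinct reals. To see this, let $p\in\mathbb P$ and $\alpha<\beta$. By (S4), some coordinate $\omega\beta+n$ is $p$-free. First decide $x_{\omega\alpha+n}$ by fixing at most one smaller free coordinate. Then give $x_{\omega\beta+n}$ the opposite value.

Say that $q$ *reads* $D\subseteq\mathbb P$ *on* $s$ if $s$ is a finite set of $q$-free coordinates and $q\cup\sigma\in D$ for every $\sigma\in2^s$. These finitely many conditions are predense below $q$.

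**Lemma 6.2.** Let $r\in\mathbf G$, let $p=^*\varphi_r$ be a system on $X_r$, let $W\in\mathcal I_r$, and let $D$ be dense open. Let $s$ be the set of $p$-free $\eta$ with $\{\eta\}\in W$. Then there are $r'\le r$ in $\mathbf G$ and a system $q=^*\varphi_{r'}$ on $X_{r'}$ such that $p\subseteq q$, $q\setminus p$ avoids $W$, and $q$ reads $D$ on $s$.

*Proof.* It suffices to achieve $q\cup\sigma\in D$ for one given $\sigma\in2^s$, since we can then repeat the argument for the others.

Take $p_1\in D$ below $p\cup\sigma$, with $p_1=^*\varphi_{r'}$ a system on $X_{r'}$ for some $r'\le r$ in $\mathbf G$. Replace its equations at the heads of $p\cup\sigma$ by those of $p\cup\sigma$. This is a finite change, and by (2) it preserves the solution set. So assume $p\cup\sigma\subseteq p_1$.

By (E2), only finitely many equations of $p_1\setminus(p\cup\sigma)$ lie in $W$. By the definition of $s$, they are all links. Fix finitely many free coordinates so that the heads of these links become constant on the solution set. Then replace these links by the corresponding constant equations. By (2), the result $p_2$ is below $p_1$. The added constant equations do not lie in $W$. Put $q=p_2\setminus\sigma$. ∎

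**Lemma 6.3.** Let $p\in\mathbb P$, and let $\langle D_\alpha:\alpha<\omega_1\rangle\in V_1$ be a sequence of dense open sets. There is $r\in\mathbf G$ such that $p\subseteq\varphi_r$ and $\varphi_r$ reads each $D_\alpha$ on a subset of $X_r$.

*Proof.* We argue by density in $\mathbb Q$, using names for $p$ and the $D_\alpha$. Extending $p$ if necessary, we may start with a condition $(r_0,b_0)$ forcing $p=\varphi_{r_0}\triangle d_0$, such that $t_0=(0,b_0,d_0,\emptyset)$ is an approximation.

Build a fusion sequence from $r_0$. By bookkeeping, treat all pairs $(t,\alpha)$, where $t=(\beta,b,d,W)$ is an approximation whose guard belongs to a fixed cofinal subset of $\mathcal I_\beta$ of size at most $\aleph_1$.

To treat $(t,\alpha)$ at a step $\gamma\ge\beta$, apply Lemma 6.2 to $p_t$, $W$ and $D_\alpha$ in an extension by a $\mathbb Q$-generic containing $(r_\gamma,b)$. By the forcing theorem, we obtain in $V$ a stage $r_{\gamma+1}\le r_\gamma$, a finite set $s$, and an approximation
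$$t'=(\gamma+1,\ b',\ d',\ W\cup\Sigma(s))\le t$$
such that $(r_{\gamma+1},b')$ forces that $p_{t'}$ reads $D_\alpha$ on $s$. Here, if a stronger stage is needed to force this statement, we raise the approximation to that stage. The guard $\Sigma(s)$ keeps $s$ free, so the statement is preserved.

For each $\alpha$, the resulting approximations $t'$ are dense in $\mathbb A$. So for any nonzero $c\in\mathbb B_{\omega_1}$ below $t_0$, the condition $(r_{\omega_1},c)\le(r_0,b_0)$ forces that $r_{\omega_1}$ is as required. ∎

### 6.3. The invariants

Let $V_2$ be a $\mathbb P$-generic extension of $V_1$.

**Domination.** By Lemma 6.3, for every $f:\omega_1\to\mathrm{Ord}$ in $V_2$ there is a sequence of finite sets $\langle a_\alpha:\alpha<\omega_1\rangle\in V_1$ with $f(\alpha)\in a_\alpha$ for all $\alpha$. Hence $\omega_1$ and $\omega_2$ are preserved. With the chain condition, all cofinalities are preserved. Moreover, ${}^{\omega_1}\omega\cap V_1$ is a dominating family of size $\aleph_2$. Thus $\mathfrak d(\omega_1,\omega)=\aleph_2$.

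**Cardinal arithmetic.** Let $\dot Y$ be a $\mathbb P$-name for a subset of $\omega_1$, and let $p_0\in\mathbb P$. Lemma 6.3 gives $r\in\mathbf G$ with $\varphi_r\le p_0$, and a sequence in $V_1$ of functions $h_\alpha:2^{s_\alpha}\to2$, with $s_\alpha\subseteq X_r$ finite, such that
$$\varphi_r\Vdash\dot Y=\{\alpha:h_\alpha(x)=1\}.\tag{8}$$
Counting such sequences with Lemma 6.1 gives $2^{\aleph_1}\le(\lambda^{\aleph_1})^V$. Counting those of length $\omega$ gives $2^{\aleph_0}\le(\lambda^{\aleph_0})^V=\lambda$. We have added $\lambda$ distinct reals, so $2^{\aleph_0}=\lambda$. In Case A we also get $2^{\aleph_1}=\aleph_3$.

**Uncountable subsets.** By Lemma 6.1, the sequence in (8) has a $\mathbb B_{r_1}$-name for some $r_1\le r$ in $\mathbf G$. At every stage $r_2\le r_1$, we can apply either part of Proposition 5.1 to this name and to a name for a system $p=^*\varphi_{r_2}$ containing $\varphi_r$. By density, one of the resulting stages $r'$ belongs to $\mathbf G$. Then $\varphi_{r'}\le p\le\varphi_r$ in $\mathbb P$.

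Suppose that $p_0$ forces $\dot Y$ to be uncountable. Then so does $p$, and therefore uncountably many $h_\alpha$ take the value $1$ on $[p]$. By part (a), $\varphi_{r'}$ forces that $\dot Y$ contains an uncountable set from $V_1$. There are only $\aleph_2$ such sets, so $\pi(\omega_1)=\aleph_2$. This completes the proof of Theorem B.

**The ultrafilter.** In Case A, put
$$\mathcal F_\infty=\bigcup_{r\in\mathbf G}\mathcal F_r .$$
This family is contained in $\mathcal P(\omega_1)\cap V_1$, so it has size at most $\aleph_2$. Its finite intersections are uncountable.

For arbitrary $\dot Y$ and $p_0$, use part (b) in the density argument above. We get $A\in\mathcal F_\infty$ and $\varphi_{r'}\le p_0$ forcing either $A\subseteq\dot Y$ or $A\cap\dot Y=\emptyset$. So in $V_2$, every subset of $\omega_1$ contains or is disjoint from a member of $\mathcal F_\infty$.

Hence $\mathcal F_\infty$ is a base of a uniform ultrafilter on $\omega_1$, and $\mathfrak u(\omega_1)=\aleph_2$. This completes the proof of Theorem A. ∎

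## 7. The failure of CH is necessary

The forcing of [3] makes the dominating number of ${}^{\omega_1}\omega_1$ small while preserving CH. This is impossible for the ultrafilter number.

**Proposition 7.1.** CH implies $\mathfrak u(\omega_1)=2^{\aleph_1}$.

*Proof.* We may assume $2^{\aleph_1}>\aleph_2$. Let $U$ be a uniform ultrafilter on $\omega_1$. We first recall the classical argument that $U$ is regular.

By CH, coding the maps $\alpha\mapsto y{\restriction}\alpha$, for $y\in2^{\omega_1}$, gives $\aleph_3$ eventually different functions $\omega_1\to\omega_1$. One of them has $\aleph_2$ predecessors modulo $U$. Injecting its values into $\omega$, we get $\aleph_2$ eventually different partial functions into $\omega$ with domains in $U$. One of these, $g$, has $\aleph_1$ predecessors $g_\xi$, $\xi<\omega_1$. Put
$$s_\alpha=\{\xi: g_\xi(\alpha)<g(\alpha),\text{ and no }\zeta<\xi\text{ has }g_\zeta(\alpha)=g_\xi(\alpha)\}.$$
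Each $s_\alpha$ is finite, and each $\xi$ belongs to $s_\alpha$ for $U$-almost all $\alpha$.

By CH, list as $\langle a_\xi:\xi<\omega_1\rangle$ all countably infinite subsets of levels of $2^{<\omega_1}$. For each $\alpha$, choose nodes $t^0_{\alpha\xi},t^1_{\alpha\xi}\in a_\xi$, for $\xi\in s_\alpha$, all pairwise incomparable. This is possible by working from the highest level down. For $y\in2^{\omega_1}$ let
$$A_y=\{\alpha: y\text{ extends }t^1_{\alpha\xi}\text{ for some }\xi\in s_\alpha\}.$$

Any countably infinite set of $y$'s restricts injectively onto some $a_\xi$. Whenever $\xi\in s_\alpha$, some of these sets $A_y$ contain $\alpha$ and some do not. Therefore each member of $U$ is contained in, or disjoint from, only finitely many of the $A_y$. So every base of $U$ has size $2^{\aleph_1}$. ∎

In Case A we used $\lambda=\omega_3$ to make the roots of $\Delta$-systems initial segments. We do not know whether $\mathfrak u(\omega_1)=\aleph_2$ is consistent with $2^{\aleph_1}>\aleph_3$.
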